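\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\hRic}{\widehat{\operatorname{Ric}}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Efimov's theorem in the four-sphere]
{Efimov's theorem for hypersurfaces of the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no complete hypersurface of the unit sphere $\Sph^4$ has
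non-positive Ricci curvature. No bound on the second fundamental form and no
condition on the mean curvature is assumed. The result is quantitative and is
obtained in three stages. First, we show that a complete hypersurface with
$\Ric\le1$ is compact; the proof rests on a positive, divergence-free tensor
carried by a parallel hypersurface. Second, we show that the Ricci curvature
exceeds $1$ somewhere if the hypersurface is embedded, or if it is immersed and
not diffeomorphic to $\Sph^3$. The constant $1$ is optimal in both cases.
Third, we show that the Ricci curvature of every complete immersed hypersurface
exceeds $2/3$ somewhere. For self-intersecting three-spheres the best constant,
which lies between $2/3$ and $1$, is not determined.
\end{abstract}

\maketitle

\section{Introduction}
\label{S-intro}

This paper is concerned with the question of how small the Ricci curvature of a
complete, connected Riemannian three-manifold $(M,g)$ can be, if there is a
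smooth isometric immersion
$$
f:M\to\Sph^4\subset\R^5
$$
into the unit sphere. The model is Efimov's theorem \cite{efimov}, by which the
Gauss curvature of a complete surface in $\R^3$ cannot stay below a negative
constant. Reilly \cite{reilly} and Yau \cite{yau} asked for an extension to the
Ricci curvature of hypersurfaces, and Smyth and Xavier \cite{smythxavier}
obtained it in $\R^4$. Their proof relies on Euclidean convexity. In the sphere
even closed hypersurfaces cause a difficulty, since they need not have a convex
point.

We establish the spherical counterpart in the following form. Every complete
hypersurface of $\Sph^4$ has a unit tangent vector $v$ with
\begin{equation}
\label{main1}
\Ric(v,v)>\frac23 .
\end{equation}
In particular, its Ricci curvature cannot be everywhere non-positive. If $f$ is
injective, or if $M$ is not diffeomorphic to $\Sph^3$, then there is a unit
vector with
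\begin{equation}
\label{main2}
\Ric(v,v)>1 ,
\end{equation}
and products of a short circle with a two-sphere show that this constant cannot
be raised. We have not been able to prove \eqref{main2} for three-spheres with
self-intersections.

The argument is arranged as follows. In Section~\ref{S-struct} we attach two
positively curved parallel hypersurfaces to a hypersurface with $\Ric\le1$. One
of them is complete, and in Section~\ref{S-compact} a conservation law on it
rules out non-compact examples (Theorem~\ref{T-compact}). The other one is the
polar hypersurface. In Section~\ref{S-height} we compare the critical points of
the height functions of $f$ and of its polar, and we count them by integration.
Morse theory then gives \eqref{main2} in Section~\ref{S-optimal}
(Theorem~\ref{T-optimal}). The remaining case of immersed spheres is treated in
Section~\ref{S-spheres}, where a four-dimensional Gauss--Bonnet formula bounds
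the total scalar curvature of the polar and yields \eqref{main1}
(Theorem~\ref{T-general}).

The use of parallel hypersurfaces in this subject goes back to
\cite{smythxavier}. Efimov's inequality in spheres was taken up by Smyth
\cite{smyth}, and Hasanis and Vlachos \cite{hasanisvlachos} proved
$\sup\Ric\ge n-2$ for complete {\sl minimal} hypersurfaces of $\Sph^{n+1}$. The
passage to the positively curved polar comes from that line of work. The
averaging of Morse inequalities is due to Chern and Lashof \cite{chernlashof},
and Lemma~\ref{L-moore} below is a case of an inequality of Moore \cite{moore}.
For more recent work on the Euclidean problem see \cite{barretofontenele}.

\section{Structure equations for parallel hypersurfaces}
\label{S-struct}

Let $N$ be a local unit normal of $f$ in $\Sph^4$. The shape operator $A$ is
defined by $dN=-df\circ A$. Its eigenvalues are denoted by $k_1,k_2,k_3$, and
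$e_1,e_2,e_3$ are corresponding orthonormal eigenvectors. The letters $i,j,l$
stand for a permutation of $1,2,3$. By the Gauss equation, the curvature
operator of a hypersurface of $\Sph^4$ is diagonal in the basis $e_i\wedge e_j$,
with eigenvalues $1+k_ik_j$. Hence all sectional curvatures lie between the
least and the largest of these three numbers, and the Ricci tensor is diagonal
with
\begin{equation}
\label{gauss}
\Ric(e_i,e_i)=2+k_i(k_j+k_l).
\end{equation}
We shall work under the hypothesis
\begin{equation}
\label{hyp}
\Ric\le(2-\lambda)\,g\qquad\text{for a constant }\lambda\ge1 .
\end{equation}
Only the values $\lambda=1$ and $\lambda=4/3$ will be needed.

\begin{lemma}[Principal curvatures]
\label{L-algebra}
Under \eqref{hyp} there is a global unit normal $N$ for which
$$
k_1=a,\qquad k_2=b,\qquad k_3=-c,\qquad 0<a\le b,
$$
and
\begin{equation}
\label{abc}
c\ge b+\frac\lambda a .
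\end{equation}
In particular $c>b$, $\;bc\ge ac>\lambda$, and $c\ge2\sqrt\lambda$.
\end{lemma}

\begin{proof}
By \eqref{gauss} we have $k_i(k_j+k_l)\le-\lambda$ for each $i$. Thus no $k_i$
vanishes, and the three do not have the same sign. At each point exactly one of
the two unit normals makes two of them positive, and this choice is continuous.
The inequality for $i=1$ is \eqref{abc}. The other claims follow from it, the
last one because $c\ge a+\lambda/a$.
\end{proof}

We keep this normal from now on. The two parallel hypersurfaces of interest are
the {\sl polar} $N:M\to\Sph^4$, and the hypersurface
$$
\hat f:=\frac{f-N}{\sqrt2},\qquad\text{with normal}\quad
\hat N:=\frac{f+N}{\sqrt2}.
$$
Quantities belonging to the polar carry a star, and those belonging to $\hat f$
carry a hat. Volume forms are denoted by $d\mu$, $d\mu^*$, $d\hat\mu$.

\begin{proposition}[Curvature of the parallel hypersurfaces]
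\label{P-parallel}
Assume \eqref{hyp}.
\begin{enumerate}[1.]
\item The polar is an immersion, $d\mu^*=abc\,d\mu$, and the eigenvalues of the
curvature operator of its metric $g^*$ satisfy
\begin{equation}
\label{polar}
K^*_{12}=1+\frac1{ab},\qquad K^*_{13},\,K^*_{23}>1-\frac1\lambda .
\end{equation}
\item The map $\hat f$ is an immersion and its metric $\hat g$ is complete. Its
shape operator $B$ has the eigenvalues $\kappa_i=(k_i-1)/(k_i+1)$, and
\begin{equation}
\label{kappa}
-1<\kappa_1\le\kappa_2<1<\kappa_3\le3,\qquad |\kappa_i\kappa_j|<1 .
\end{equation}
The sectional curvatures of $\hat g$ lie in $(0,2)$, and its scalar curvature is
at least $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $A$ is invertible, $N$ is an immersion with unit normal $f$ and shape
operator $A^{-1}$. Therefore $K^*_{ij}=1+(k_ik_j)^{-1}$, and \eqref{polar}
follows from Lemma~\ref{L-algebra}.

Next, we have
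$$
\sqrt2\,d\hat f=df\circ(I+A),\qquad \sqrt2\,d\hat N=df\circ(I-A).
$$
As $c\ge2$, we have $|1+k_i|\ge1$ for all $i$. Hence $\hat g\ge g/2$ is a
complete metric, and $B=(A-I)(A+I)^{-1}$. This gives the first part of
\eqref{kappa}. For the second part, write
$$
1+\kappa_i\kappa_j=\frac{2(1+k_ik_j)}{(1+k_i)(1+k_j)},\qquad
1-\kappa_i\kappa_j=\frac{2(k_i+k_j)}{(1+k_i)(1+k_j)} .
$$
For the pair $(1,2)$ all numerators and denominators are positive. For the other
two pairs they are all negative, because $bc\ge ac>1$ and $c>b\ge a$. Finally,
two of the three numbers $\kappa_i$ have a non-negative product. So one of the
positive numbers $1+\kappa_i\kappa_j$ is at least $1$, which gives the bound on
the scalar curvature.
\end{proof}

Note that $g^*$ is not known to be complete, and that the curvature of $\hat g$
is not known to stay away from zero. Myers' theorem therefore applies to neither
metric.

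\section{A conservation law and compactness}
\label{S-compact}

In this section we assume \eqref{hyp} with $\lambda=1$. All norms, balls and
differential operators refer to $\hat g$, and we identify self-adjoint
endomorphisms with quadratic forms.

\subsection*{A positive divergence-free tensor}

Let $\cof B$ be the cofactor tensor of $B$, and set
$$
T:=I-\cof B .
$$
The tensors $T$ and $\hRic$ are diagonal in the principal directions, with
eigenvalues
$$
T_i=1-\kappa_j\kappa_l,\qquad
\hRic_i=(1+\kappa_i\kappa_j)+(1+\kappa_i\kappa_l).
$$

\begin{proposition}[Conservation law]
\label{P-cons}
The tensor $T$ is positive definite and divergence-free. For every $\delta>0$
there is a constant $C_\delta$ such that
\begin{equation}
\label{TRic}
T\le\delta\,\hat g+C_\delta\,\hRic .
\end{equation}
\end{proposition}

\begin{proof}
Positivity follows from \eqref{kappa}. In an orthonormal frame, with summation
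over repeated indices,
$$
(\cof B)_{p\alpha}
=\tfrac12\,\varepsilon_{pqr}\,\varepsilon_{\alpha\beta\gamma}\,
B_{q\beta}B_{r\gamma}.
$$
The divergence of this tensor vanishes, since $\nabla_pB_{q\beta}$ is symmetric
in $p,q$ by the Codazzi equation.

Let $\mathcal K\subset[-1,1]^2\times[1,3]$ be the closure of the set of triples
$(\kappa_1,\kappa_2,\kappa_3)$ which occur on $M$. On this compact set the
functions $T_i$ and $\hRic_i$ are continuous, and $1+\kappa_i\kappa_j\ge0$. To
obtain \eqref{TRic} it is enough to check that $T_i=0$ at each point of
$\mathcal K$ where $\hRic_i=0$. At such a point
$$
\kappa_j=\kappa_l=-1/\kappa_i .
$$
If $i\ne3$, one of $\kappa_j,\kappa_l$ is at least $1$ and the other is at most
$1$. Both then equal $1$, and $T_i=0$. If $i=3$ and $\kappa_3=1$, then
$\kappa_1=\kappa_2=-1$, and again $T_i=0$. Suppose finally that $i=3$ and
$\kappa_3>1$. Then none of the three coordinates equals $1$, so $a,b,c$ are
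continuous functions of the triple near this point, and their values there
satisfy $a=b=1/c>0$. The inequality \eqref{abc} passes to the limit and reads
$c\ge b+c$. This case is therefore impossible.
\end{proof}

\subsection*{Exclusion of non-compact hypersurfaces}

To exploit \eqref{TRic} we need to integrate the Ricci curvature along the
gradient of a function whose Laplacian is controlled only in $L^1$.

\begin{lemma}
\label{L-bochner}
There is an absolute constant $C$ such that, on every complete three-manifold
with Ricci curvature in $[0,4]$, all $h\in C_c^\infty$ satisfy
$$
\int\Ric(\nabla h,\nabla h)\le C\,\|\nabla h\|_{L^\infty}\|\Delta h\|_{L^1}.
$$
\end{lemma}

\begin{proof}
Bochner's formula gives
$\int\Ric(\nabla\phi,\nabla\phi)\le\|\Delta\phi\|_{L^2}^2$ for
$\phi\in C^\infty_c$. On a complete manifold $\Delta$ is essentially
self-adjoint, so this inequality extends to its whole domain. Let $P=e^{\Delta}$
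be the heat operator at time one, and let $\sigma$ be the spectral measure of
$-\Delta$ associated with $h$. Splitting $h=Ph+(h-Ph)$ and using
$se^{-s}\le1-e^{-s}\le1$, we get
$$
\aligned
\int\Ric(\nabla h,\nabla h)
&\le2\|\Delta Ph\|_{L^2}^2+8\|\nabla(h-Ph)\|_{L^2}^2\\
&=\int_0^\infty\bigl(2s^2e^{-2s}+8s(1-e^{-s})^2\bigr)\,d\sigma(s)\\
&\le10\int_0^\infty s(1-e^{-s})\,d\sigma(s)
=10\int(-\Delta h)(h-Ph).
\endaligned
$$
Since the Ricci curvature is non-negative, the kernel $p(x,\cdot)$ of $P$ has
mass one, and
$$
p(x,y)\le \frac{C}{\vol B(x,1)}\,e^{-d(x,y)^2/5}
$$
by Li and Yau \cite{liyau}. Moreover $\vol B(x,r)\le r^3\vol B(x,1)$ for $r\ge1$
by the Bishop--Gromov inequality. It follows that
$$
|h-Ph|(x)\le\|\nabla h\|_{L^\infty}\int d(x,y)\,p(x,y)\,dy
\le C\|\nabla h\|_{L^\infty},
$$
which proves the lemma.
\end{proof}

We also use two known results.
\begin{enumerate}[(a)]
\item (Greene and Wu \cite{greenewu}.) A complete non-compact manifold of
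positive sectional curvature carries a smooth, Lipschitz, strictly convex
exhaustion function.
\item (Petrunin \cite{petrunin}.) On a complete $n$-manifold with sectional
curvature at least $-1$, the integral of the scalar curvature over a unit ball
is bounded above by a constant depending only on $n$. By scaling, if $n=3$ and
the sectional curvature is non-negative, then $\int_{B(x,r)}\scal\le Cr$ for all
$r>0$.
\end{enumerate}

\begin{theorem}[Compactness]
\label{T-compact}
A complete immersed hypersurface of $\Sph^4$ with $\Ric\le g$ is compact.
\end{theorem}

\begin{proof}
Suppose that $M$ is not compact. By Proposition~\ref{P-parallel} we may apply
(a) to $\hat g$. Let $u$ be the resulting function, normalized so that
$|\nabla u|\le1$ and $\min u=u(o)=0$.

\smallskip
\noindent{\sl Step 1: Linear volume growth.}
Choose $r_0$ so that the open ball $B(o,r_0)$ contains $\{u\le1\}$. Convexity
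along minimizing geodesics from $o$ gives $u(x)\ge d(o,x)/r_0$ outside this
ball. Thus $\{u\le R\}\subset\overline B(o,r_0R)$ for $R\ge1$. The scalar
curvature of $\hat g$ is at least $2$, so (b) yields a constant $C_0$ with
\begin{equation}
\label{linear}
\vol\{u\le R\}\le C_0R,\qquad R\ge1 .
\end{equation}

\smallskip
\noindent{\sl Step 2: Integrability of the Ricci term.}
Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $(-\infty,1]$,
$\chi=0$ on $[2,\infty)$ and $|\chi'|\le2$. For $R\ge1$ the function
$$
h_R:=-R\int_{u/R}^\infty\chi(s)\,ds
$$
is smooth and compactly supported, and
$$
\nabla h_R=\chi(u/R)\nabla u,\qquad
\Delta h_R=\chi(u/R)\,\Delta u+R^{-1}\chi'(u/R)\,|\nabla u|^2 .
$$
The first term of $\Delta h_R$ is non-negative, the second is non-positive, and
their integrals cancel. By \eqref{linear},
$$
\|\Delta h_R\|_{L^1}\le4R^{-1}\vol\{u\le2R\}\le8C_0 .
$$
Applying Lemma~\ref{L-bochner} and letting $R\to\infty$, we find
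\begin{equation}
\label{finite}
E:=\int_M\hRic(\nabla u,\nabla u)\,d\hat\mu<\infty .
\end{equation}

\smallskip
\noindent{\sl Step 3: The flux of $T$.}
We integrate the divergence of the compactly supported vector field
$\chi(u/R)\,T\nabla u$. By Proposition~\ref{P-cons}, \eqref{linear} and
\eqref{finite},
$$
\aligned
\int_M\chi(u/R)\,\langle T,\nabla^2u\rangle\,d\hat\mu
&=\frac1R\int_M|\chi'(u/R)|\;T(\nabla u,\nabla u)\,d\hat\mu\\
&\le4C_0\,\delta+\frac{2C_\delta E}{R}.
\endaligned
$$
The integrand on the left is non-negative. Letting $R\to\infty$ and then
$\delta\to0$ shows that $\langle T,\nabla^2u\rangle$ vanishes identically. Since
$T$ is positive definite and $\nabla^2u\ge0$, this forces $\nabla^2u=0$,
contrary to the strict convexity of $u$.
\end{proof}

\section{Integral formulas for height functions}
\label{S-height}

We continue to assume \eqref{hyp}, so that $M$ is now closed. Consider the map
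$$
\Phi:M\times(\R/2\pi\mathbb Z)\to\Sph^4,\qquad
\Phi(x,t):=\cos t\,f(x)+\sin t\,N(x).
$$
The absolute value of its Jacobian is
$$
J(x,t)=\prod_{i=1}^3|\cos t-k_i\sin t|
=\prod_{i=1}^3\frac{|\sin(\theta_i-t)|}{|\sin\theta_i|},
\qquad\theta_i:=\arctan\frac1{k_i}.
$$
By Lemma~\ref{L-algebra}, and in particular because $ac>1$, these angles satisfy
\begin{equation}
\label{angles}
\theta_3<0<\theta_2\le\theta_1,\qquad\theta_1-\theta_3<\frac\pi2 .
\end{equation}
For each $x$, the set where $J(x,\cdot)\ne0$ consists of the arcs
$$
\cA:=(\theta_3,\theta_2),\qquad
\cB:=(\theta_2,\theta_1),\qquad
\cC:=(\theta_1-\pi,\theta_3)
$$
and of their translates $\cA',\cB',\cC'$ by $\pi$. The arcs $\cB,\cB'$ may be
empty.

Let $e$ be a regular value of $\Phi$; by Sard's theorem almost every point of
$\Sph^4$ is one. If $\mathcal I$ is one of the six arcs, let $n_{\mathcal I}(e)$
be the number of solutions of $\Phi(x,t)=e$ with $t\in\mathcal I(x)$. Since $J$
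has period $\pi$ in $t$, the area formula gives
\begin{equation}
\label{area}
\int_{\Sph^4}n_{\mathcal I}=\int_{\Sph^4}n_{\mathcal I'}
=V_{\mathcal I}:=\int_M\int_{\mathcal I(x)}J\,dt\,d\mu,
\qquad \mathcal I=\cA,\cB,\cC .
\end{equation}

\begin{lemma}[Indices of the height functions]
\label{L-index}
Let $e$ be a regular value of $\Phi$. Then $-\langle f,e\rangle$ and
$\langle N,e\rangle$ are Morse functions on $M$ with the same critical points.
These are the points $x$ such that $e=\Phi(x,t)$ for some, necessarily unique,
$t$. The indices depend on the arc containing $t$ as follows:
$$
\begin{array}{c|cccccc}
 &\cC&\cA&\cB&\cC'&\cA'&\cB'\\ \hline
-\langle f,e\rangle&1&0&1&2&3&2\\
\phantom{-}\langle N,e\rangle&0&1&2&3&2&1
\end{array}
$$
\end{lemma}

\begin{proof}
With respect to $g$ we have
$\nabla\langle N,e\rangle=-A\nabla\langle f,e\rangle$. Hence both gradients
vanish exactly when $e$ lies in the plane spanned by $f(x)$ and $N(x)$. At such
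a point the Gauss formula gives
$$
\Hess\bigl(-\langle f,e\rangle\bigr)=\cos t\,I-\sin t\,A,\qquad
\Hess\langle N,e\rangle=A\,(\cos t\,I-\sin t\,A).
$$
The eigenvalues of the first Hessian are $\sin(\theta_i-t)/\sin\theta_i$. Those
of the second have the signs of $\sin(\theta_i-t)$. The table now follows from
\eqref{angles}.
\end{proof}

The next inequality reflects the positive curvature of the polar; compare
\cite{moore}.

\begin{lemma}[Moore's inequality]
\label{L-moore}
One has $V_\cC>V_\cA+V_\cB$.
\end{lemma}

\begin{proof}
Fix $x$, and put $D=\theta_1-\theta_3<\pi/2$. For $0<\beta<D$ and
$\alpha_i=\theta_i-\theta_3\in[0,D]$ we have
$\sin(\alpha_i+\beta)\ge|\sin(\alpha_i-\beta)|$. Therefore
$$
J(x,\theta_3-\beta)\ge J(x,\theta_3+\beta).
$$
As $\beta$ ranges over $(0,D)$, the point $\theta_3+\beta$ covers $\cA\cup\cB$.
The point $\theta_3-\beta$ covers a subarc of $\cC$ of length $D$, while $\cC$
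has length $\pi-D>D$ and $J>0$ on it. It remains to integrate in $\beta$ and
$x$.
\end{proof}

\section{The optimal inequality}
\label{S-optimal}

\subsection*{An example}

For $0<r<1$ the product $\Sph^1(r)\times\Sph^2(\sqrt{1-r^2})$ is a closed
embedded hypersurface of $\Sph^4$. The eigenvalues of its Ricci tensor are
$$
0,\qquad\frac1{1-r^2},\qquad\frac1{1-r^2},
$$
and the largest one tends to $1$ as $r\to0$. The universal covers are
non-compact immersed examples with the same eigenvalues. Hence the constant in
Theorem~\ref{T-compact}, as well as the one in the next theorem, cannot be
increased.

\subsection*{Embedded hypersurfaces and hypersurfaces other than spheres}

\begin{theorem}[Optimal bound]
\label{T-optimal}
Let $f:M\to\Sph^4$ be a complete, connected, immersed hypersurface. Assume that
$f$ is injective, or that $M$ is not diffeomorphic to $\Sph^3$. Then
$\Ric(v,v)>1$ for some unit vector $v$.
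\end{theorem}

\begin{proof}
Suppose that $\Ric\le g$. By Theorem~\ref{T-compact} the manifold $M$ is closed.
We will show that
\begin{equation}
\label{morse}
n_\cC(e)\le n_\cA(e)+n_{\cB'}(e)\qquad\text{for almost every }e\in\Sph^4 .
\end{equation}
In view of \eqref{area}, this contradicts Lemma~\ref{L-moore}.

\smallskip
\noindent{\sl Case 1: $M$ is not simply connected.}
For a regular value $e$, the Morse function $\langle N,e\rangle$ provides a CW
complex homotopy equivalent to $M$. By Lemma~\ref{L-index} it has $n_\cC$
vertices and $n_\cA+n_{\cB'}$ edges. Its one-skeleton is connected, and it is
not a tree because $\pi_1(M)\neq1$. So there are at least as many edges as
vertices, which is \eqref{morse}.

\smallskip
\noindent{\sl Case 2: $M$ is simply connected.}
Since $\hat g$ has positive curvature, $M$ is diffeomorphic to $\Sph^3$ by
Hamilton's theorem \cite{hamilton}. By assumption $f$ is then injective, hence
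an embedding. Let $\Omega$ be the closure of the component of
$\Sph^4\setminus f(M)$ into which $N$ points. The Mayer--Vietoris sequence shows
that $H_1(\Omega)$ is a direct summand of $H_1(M)=0$.

Let $e$ be a regular value with $\pm e\notin f(M)$, and consider the function
$y\mapsto-\langle y,e\rangle$ on $\Omega$. By Morse theory on manifolds with
boundary (see for instance \cite{laudenbach}), $\Omega$ is homotopy equivalent
to a CW complex with the following cells. There is one for each interior
critical point, and one for each critical point of the restriction to
$\partial\Omega$ at which the gradient points inward. In both cases the
dimension of the cell is the index.

The only possible interior critical points are $e$ and $-e$, of index $0$ and
$4$. At a boundary critical point with $e=\Phi(x,t)$ the gradient is
$-\sin t\,N(x)$, and it points inward exactly when $\sin t<0$. By
\eqref{angles}, this holds on all of $\cC$ and $\cB'$, and nowhere on $\cC'$ and
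$\cB$. By Lemma~\ref{L-index}, the numbers $m_q$ of $q$-cells thus satisfy
$$
m_0\le1+n_\cA,\qquad m_1=n_\cC,\qquad m_2=n_{\cB'} .
$$
The strong Morse inequality
$$
m_2-m_1+m_0\ge b_2(\Omega)-b_1(\Omega)+b_0(\Omega)\ge1
$$
now gives \eqref{morse}.
\end{proof}

\section{Immersed spheres}
\label{S-spheres}

A three-sphere with self-intersections need not bound a domain, so the argument
of Case~2 is not available. The signs of the principal curvatures alone give no
contradiction either: the universal cover of Cartan's minimal isoparametric
hypersurface is an immersed three-sphere, and its nearby parallel hypersurfaces
have invertible, indefinite shape operators. We therefore replace Morse
inequalities by a curvature estimate for the polar.

\subsection*{A bound for the total scalar curvature}

We use the following theorem of Deruelle \cite{deruelle}. Let $(X,\gamma)$ be a
closed, simply connected manifold whose curvature operator is at least $1$. Then
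there is a complete expanding gradient Ricci soliton $(Y,\bar g,\varphi)$, that
is,
$$
\nabla^2\varphi=\Ric_{\bar g}+\tfrac12\bar g,
$$
which has non-negative curvature operator and is smoothly asymptotic to the cone
over $X$. The last property implies that the complement of a compact subset of
$Y$ is identified with $(r_0,\infty)\times X$, in such a way that the pullbacks
of $\rho^{-2}\bar g$ under the dilations $r\mapsto\rho r$ converge to
$dr^2+r^2\gamma$ in $C^\infty_{\mathrm{loc}}$ as $\rho\to\infty$. The next
statement is a direct consequence of this theorem and of the Gauss--Bonnet
formula.

\begin{proposition}[Total scalar curvature]
\label{P-total}
If $(X,\gamma)$ is a closed, simply connected three-manifold with sectional
curvature at least $1$, then
$$
\int_X\Bigl(\frac12\scal_\gamma-1\Bigr)d\mu_\gamma\le4\pi^2 .
$$
\end{proposition}

\begin{proof}
In dimension three every two-vector is decomposable, so the curvature operator
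of $\gamma$ is at least $1$. Let $Y$ be the soliton above. Since
$\nabla^2\varphi\ge\bar g/2$, the function $\varphi$ is proper and has a single
critical point, a minimum. Hence $Y$ is contractible. For large $\rho$, the
compact domain $Y_\rho$ bounded by $\{\rho\}\times X$ is a deformation retract
of $Y$, so its Euler characteristic is $1$.

Let $h_1,h_2,h_3$ be the principal curvatures of $\partial Y_\rho$, with the
sign that makes them positive for a Euclidean ball. Let $\bar K_{ij}$ be the
sectional curvatures of $\bar g$ in the corresponding principal planes. Chern's
formula \cite{chern45} reads
$$
\aligned
4\pi^2={}&\frac18\int_{Y_\rho}\bigl(|\mathrm{Rm}|^2-4|\Ric|^2+\scal^2\bigr)\\
&+\int_{\partial Y_\rho}
\bigl(2h_1h_2h_3+h_1\bar K_{23}+h_2\bar K_{13}+h_3\bar K_{12}\bigr).
\endaligned
$$
In dimension four the interior integrand is non-negative when the sectional
curvature is non-negative \cite{chern55}. So the boundary integral is at most
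$4\pi^2$.

The boundary integral is invariant under scaling. As $\rho\to\infty$ it
therefore converges to its value on the slice $r=1$ of the cone. On that slice
$h_i=1$ and $\bar K_{ij}=K^\gamma_{ij}-1$, and the integrand equals
$$
2+\sum_{i<j}(K^\gamma_{ij}-1)=\frac12\scal_\gamma-1 .
$$
This proves the claim.
\end{proof}

\subsection*{The inequality for arbitrary immersions}

\begin{lemma}
\label{L-tube}
If \eqref{hyp} holds with $\lambda=4/3$, then at every point of $M$
$$
\int_{\cA}J\,dt<\frac13\,abc\,K^*_{12}.
$$
\end{lemma}

\begin{proof}
On $\cA$ we have
$$
J=(\cos t-a\sin t)(\cos t-b\sin t)(\cos t+c\sin t),
$$
and the three factors are positive. Put $w(t)=\cos t-c^{-1}\sin t$, so that the
third factor equals $-cw'$. Since $b\ge a>1/c$, the first two factors are at
most $w$ on $(0,\theta_2)$, and $w(\theta_2)>0$. Consequently
\begin{equation}
\label{plus}
\int_0^{\theta_2}J\,dt\le-c\int_0^{\theta_2}w^2w'\,dt\le\frac c3 .
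\end{equation}
On $(\theta_3,0)$ we substitute $s=-\tan t$ and discard the factor
$(1+s^2)^{-5/2}\le1$. This gives
$$
\aligned
\int_{\theta_3}^0J\,dt
&\le\int_0^{1/c}(1+as)(1+bs)(1-cs)\,ds
=\frac1{2c}+\frac{a+b}{6c^2}+\frac{ab}{12c^3}\\
&=abc\left(\frac1{2(ac)(bc)}+\frac1{6c^2}\Bigl(\frac1{ac}+\frac1{bc}\Bigr)
+\frac1{12c^4}\right).
\endaligned
$$
By Lemma~\ref{L-algebra} we have $ac,\,bc>4/3$ and $c^2\ge16/3$. The last
bracket is thus at most
$$
\frac9{32}+\frac3{64}+\frac3{1024}=\frac{339}{1024}<\frac13 .
$$
Together with \eqref{plus}, this bounds the integral over $\cA$ strictly by
$(c+abc)/3$. By \eqref{polar} we have $c+abc=abc\,K^*_{12}$.
\end{proof}

\begin{theorem}[Efimov's theorem in the four-sphere]
\label{T-general}
Every complete immersed hypersurface of $\Sph^4$ has a unit tangent vector $v$
with $\Ric(v,v)>2/3$. In particular, no complete three-manifold of non-positive
Ricci curvature admits a smooth isometric immersion into $\Sph^4$.
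\end{theorem}

\begin{proof}
Suppose that $\Ric\le\frac23g$, which is \eqref{hyp} with $\lambda=4/3$. After
passing to the universal cover of a component, we may assume that $M$ is simply
connected. It is closed by Theorem~\ref{T-compact}.

For every regular value $e$ of $\Phi$, the function $-\langle f,e\rangle$
attains its minimum. By Lemma~\ref{L-index} this means that $n_\cA(e)\ge1$.
Using \eqref{area}, Lemma~\ref{L-tube} and $d\mu^*=abc\,d\mu$, we obtain
\begin{equation}
\label{lower}
\frac{8\pi^2}3=\vol(\Sph^4)\le V_\cA<\frac13\int_MK^*_{12}\,d\mu^* .
\end{equation}

On the other hand, by \eqref{polar} all sectional curvatures of $g^*$ exceed
$1/4$. So Proposition~\ref{P-total} applies to $\gamma=g^*/4$, whose sectional
curvatures are $4K^*$ and whose volume form is $d\mu^*/8$. It gives
$$
\int_M\Bigl(K^*_{12}+K^*_{13}+K^*_{23}-\frac14\Bigr)d\mu^*\le8\pi^2 .
$$
Since $K^*_{13}+K^*_{23}>1/2$, we conclude that
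$\int_MK^*_{12}\,d\mu^*<8\pi^2$. This contradicts \eqref{lower}.
\end{proof}

\begin{remark}
The preceding results leave one case open. If a complete hypersurface of
$\Sph^4$ satisfies $\Ric\le g$, then it is a three-sphere with
self-intersections, and its largest Ricci curvature lies in $(2/3,1]$. We do not
know whether such a hypersurface exists.
\end{remark}

\end{document}
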